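\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{questA}{Question A}
\newtheorem*{conjB}{Conjecture B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZN}{\mathbb{Z}}
\newcommand{\QN}{\mathbb{Q}}
\newcommand{\CN}{\mathbb{C}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\DC}{\mathrm{D}^{\mathrm{b}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
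\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}

\begin{document}

\title{No phantoms without second extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every classical generator of a phantom or quasi-phantom category has a non-zero self-extension of degree at least two.
We deduce that, on every smooth complex projective surface, an exceptional collection of coherent sheaves of maximal length is full as soon as $\Ext^2$ vanishes between its members.
Thus Kuznetsov's fullness conjecture, although false in general, holds for strong collections of sheaves on all surfaces, and for all collections of vector bundles on surfaces with an effective anticanonical divisor, possibly non-reduced.
As an application, eleven is the least Picard number of a rational surface with a phantom orthogonal to an exceptional collection of vector bundles.
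\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety and $\DC(X)$ its bounded derived category of coherent sheaves.
A non-zero admissible subcategory $\CA\subset\DC(X)$ with vanishing Hochschild homology is a {\it quasi-phantom} if $K_0(\CA)$ is finite, and a {\it phantom} if $K_0(\CA)=0$.
Such categories were first found on surfaces of general type and their products \cite{BGvBS13,GO13,BGvBKS15}.
Kuznetsov \cite[Conjecture 1.10]{Kuz14} conjectured that in a category with a full exceptional collection, every exceptional collection of the same length is full.
Krah \cite{Kra24} disproved this with thirteen line bundles on the blow-up of $\PB^2$ at ten general points.
Further phantoms on rational surfaces appear in \cite{KKL+26,MXY25,HLSZ26}, and Ma--Xiong--Yang \cite{MXY26} recently found infinitely many pairwise non-equivalent ones on Krah's surface.

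On a surface of Picard number $\rho(X)$, an exceptional collection has at most $\rho(X)+2$ members. We say that it has {\it maximal length} if equality holds.
The examples above leave a basic question open.

\begin{questA}
What makes an exceptional collection of maximal length on a surface fail to be full?
\end{questA}

The known positive results concern special surfaces.
On del Pezzo surfaces, collections of maximal length are full by Kuleshov--Orlov \cite{KO95}, and there are no phantoms at all by Pirozhkov \cite{Pir23}.
Borisov--Kemboi \cite{BK25} and Ma--Xiong--Yang \cite[Appendix B]{MXY25} extended the latter result to surfaces with a {\it smooth} anticanonical curve.
Their proofs use the classification of spherical objects on an elliptic curve.
For singular curves one has the following part of \cite[Conjecture 1.3]{BK25}.

\begin{conjB}
A smooth complex projective surface with $|-K_X|\neq\emptyset$ has no phantoms.
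\end{conjB}

The purpose of this paper is to establish a constraint on all phantoms, and to use it to answer Question A for collections of sheaves on arbitrary surfaces.
The constraint holds in every dimension and characteristic.

\begin{thm}\label{main-generator}
Let $X$ be a smooth projective variety over an algebraically closed field, and let $\CA\subset\DC(X)$ be a non-zero admissible subcategory.
Suppose that $\CA$ has a classical generator $G$ with
$$
\Ext^i(G,G)=0\quad\text{for all } i\geq 2.
$$
Then $K_0(\CA)\otimes\QN\neq0$. In particular, $\CA$ is neither a phantom nor a quasi-phantom.
\end{thm}

Nothing is assumed in degrees $i\leq1$.
If $\Ext^1(G,G)$ also vanishes, then $G$ is a silting object and the conclusion is well known.
There is no such constraint in negative degrees: phantoms can have generators with no negative self-extensions, by Mattoo \cite{Mat25} and Kuznetsov--Liu--Perry \cite[Corollary 6.14]{KLP26}.
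A different general constraint is due to Liu \cite{Liu25}, who showed that phantoms have no noetherian bounded $t$-structure.

The main geometric consequence is the following.

\begin{thm}\label{main-full}
Let $X$ be a smooth complex projective surface, and let $\{E_1,\dots,E_n\}$ be an exceptional collection of coherent sheaves of maximal length.
If $\Ext^2(E_i,E_j)=0$ for all $i<j$, then the collection is full.
In particular, every strong exceptional collection of coherent sheaves of maximal length on $X$ is full.
\end{thm}

In the collections of \cite{MXY26}, all extensions between distinct members lie in degree two \cite[Proposition 5.1]{MXY26}.
Theorem \ref{main-full} shows that such extensions are unavoidable, whatever the surface and whatever the ranks of the sheaves.
We do not assume that $X$ is rational, or that $K_0(X)$ has finite rank.

Towards Conjecture B we prove the following, with no restriction on the singularities of the anticanonical divisor.

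\begin{thm}\label{main-anticanonical}
Let $X$ be a smooth complex projective surface with $|-K_X|\neq\emptyset$.
\begin{enumerate}
\item Every exceptional collection of vector bundles of maximal length on $X$ is full.
\item If $X$ is rational, then $\DC(X)$ contains no phantom $\CA$ with $\HH^{-1}(\CA)=0$.
\end{enumerate}
\end{thm}

The phantoms of \cite{Kra24,MXY25,MXY26} are orthogonal to collections of line bundles. They also have no negative Hochschild cohomology, because these collections have positive height in the sense of \cite{Kuz15}.
Theorem \ref{main-anticanonical} shows that, for phantoms with either property, Krah's surface has the least possible Picard number among rational surfaces (Corollary \ref{threshold}).
We do not prove Conjecture B in full; see Section \ref{final}.

Finally, \cite[Theorem 1.7]{KLP26} gives a bounded $t$-structure on the orthogonal complement of an exceptional collection of sheaves with no $\Hom$ between distinct members.
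On surfaces there is a counterpart for $\Ext^2$.

\begin{thm}\label{main-t}
Let $\{E_1,\dots,E_m\}$ be an exceptional collection of coherent sheaves, of any length, on a smooth projective surface.
If $\Ext^2(E_i,E_j)=0$ for all $i<j$, then $\langle E_1,\dots,E_m\rangle^\perp$ has a bounded $t$-structure.
\end{thm}

\subsection*{Strategy of the proof}
Suppose that $G$ is as in Theorem \ref{main-generator} and that its class is torsion.
We show that a direct sum $G^{\oplus N}$ {\it deforms to zero}.
To this end we measure an object $B$ by the total dimension $w(B)$ of the cohomology of its generic deformation.
Deformations are unobstructed, so $w$ does not distinguish an extension from a direct sum.
The relation in $K_0$ then forces the sequence $w(G^{\oplus N})$ to be bounded.
On the other hand, deforming with parameters in a division algebra of degree $N$ shows that $w(G^{\oplus N})$ is divisible by $N$.
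Hence it vanishes for large $N$.
The total space of the resulting deformation is an object of $\CA$, and it turns out to be silting.
On a surface, the vanishing of $\Ext^3$ between sheaves supplies a generator $G$ of the required kind.

Several ingredients are adapted from other settings.
The divisibility argument is that of the regularity lemma of Ivanyos--Qiao--Subrahmanyam \cite{IQS17} for spaces of matrices.
Deformations in non-commuting variables go back to Laudal \cite{Lau02}, and extracting a finite-dimensional module from a degeneration follows an idea of Zwara \cite{Zwa00}.
The classical prototype of Theorem \ref{main-full} is Bongartz's criterion \cite{Bon81} for tilting modules of projective dimension one.

\subsection*{Organization}
Section \ref{prelim} collects facts on generators, DG modules and iterated extensions.
Section \ref{deform} introduces $w$ and proves its two properties.
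Theorem \ref{main-generator} is proved in Section \ref{generators}, and Theorem \ref{main-full} in Section \ref{surfaces}.
Section \ref{applications} contains the proofs of Theorems \ref{main-anticanonical} and \ref{main-t}.
Section \ref{final} describes what remains open.

\subsection*{Notation and conventions}
The base field $k$ is algebraically closed, of arbitrary characteristic unless we specify $k=\CN$.
Subcategories are strictly full, and DG modules are right modules.
Power series with coefficients in a graded vector space are formed in each degree separately.

\section{Preliminaries}\label{prelim}

\subsection{Generators and DG modules}
Let $X$ be a smooth projective variety.
An admissible subcategory $\CB\subset\DC(X)$ gives a semi-orthogonal decomposition $\DC(X)=\langle\CA,\CB\rangle$ with $\CA=\CB^\perp$.
Thus $K_0(X)=K_0(\CA)\oplus K_0(\CB)$, and every object $V$ has a functorial triangle
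\begin{equation}\label{decomposition}
B_V\longrightarrow V\longrightarrow A_V,\qquad B_V\in\CB,\quad A_V\in\CA.
\end{equation}
An object is a {\it classical generator} of a triangulated category if no proper thick subcategory contains it.
If $V$ is a classical generator of $\DC(X)$, then $A_V$ is one of $\CA$.

\begin{prop}[{\cite[Theorem 4]{Orl09}}]\label{orlov}
If $\CO_X(1)$ is very ample and $m\in\ZN$, then $\bigoplus_{i=0}^{\dim X}\CO_X(m+i)$ is a classical generator of $\DC(X)$.
\end{prop}

The next statement is standard; see \cite[\S3]{Orl16} and \cite[Lemma 2.8]{TV07}.

\begin{prop}\label{dg-model}
Let $G$ be a classical generator of an admissible subcategory $\CA\subset\DC(X)$.
Then there are a smooth and proper DG algebra $\Lambda$ and an equivalence $\CA\simeq\Perf(\Lambda)$ sending $G$ to $\Lambda$.
A DG $\Lambda$-module is perfect if and only if its total cohomology is finite-dimensional.
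\end{prop}

We also need the homological perturbation lemma; see \cite{Cra04}.
Let $(B,d)$ be a complex of vector spaces with cohomology $H$.
Choose chain maps $i\colon H\to B$, $p\colon B\to H$ and a homotopy $h$ such that $pi=1$, $1-ip=dh+hd$, and $hi$, $ph$, $h^2$ vanish.
Write $k[[x]]=k[[x_1,\dots,x_r]]$.

\begin{lem}\label{perturbation}
Let $\delta\in\End^1(B)[[x]]$ have no constant term and satisfy $(d+\delta)^2=0$.
Then $(B[[x]],d+\delta)$ is homotopy equivalent over $k[[x]]$ to $(H[[x]],\partial_\delta)$, where
\begin{equation}\label{transfer}
\partial_\delta=\sum_{n\geq0}(-1)^n\,p\,\delta\,(h\delta)^n\,i.
\end{equation}
\end{lem}

\subsection{Iterated extensions}
For classes of objects $\mathcal{U}$ and $\mathcal{V}$, let $\mathcal{U}*\mathcal{V}$ be the class of objects $B$ admitting a triangle $U\to B\to V$ with $U\in\mathcal{U}$ and $V\in\mathcal{V}$.
This operation is associative.
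For an object $G$ and a finite list of integers $J=(j_1,\dots,j_m)$, set
$$
G[J]:=G[j_1]*\cdots*G[j_m],\qquad \mathrm{ind}(J):=\sum_{s=1}^m(-1)^{j_s}.
$$
The empty list gives the zero object.
The union $[G]$ of all $G[J]$ is the triangulated subcategory generated by $G$. The direct summands of its objects form the thick subcategory generated by $G$.
We write $[G]_{\leq c}$, respectively $[G]_{\geq c}$, for the union over the lists whose entries are all $\leq c$, respectively all $\geq c$.

\begin{lem}\label{sorting}
Suppose that $\Ext^i(G,G)=0$ for $i\geq2$.
If $J'$ is the non-decreasing rearrangement of $J$, then $G[J]\subset G[J']$.
In particular, $[G]=[G]_{\leq c}*[G]_{\geq c+1}$ for every $c\in\ZN$.
\end{lem}

\begin{proof}
If $j>j'$, then $\Hom(G[j'],G[j+1])=0$.
So every object of $G[j]*G[j']$ is isomorphic to $G[j]\oplus G[j']$, and lies in $G[j']*G[j]$.
Apply this repeatedly to adjacent entries of $J$.
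\end{proof}

\section{Generic deformations}\label{deform}

In this section, $\Lambda$ is a smooth and proper DG algebra, and a {\it module} is a perfect h-projective DG $\Lambda$-module.
For a module $(B,d)$, let $\End^\bullet_\Lambda(B)$ be its DG algebra of endomorphisms. Its differential is $[d,-]$ and its cohomology is $\Ext^\bullet(B,B)$.

\begin{defn}
A {\it deformation} of $B$ over $k[[x]]$ is a series $\delta\in\End^1_\Lambda(B)[[x]]$ without constant term such that $(d+\delta)^2=0$.
Let $w(B,\delta)$ be the rank over $k[[x]]$ of the total cohomology of $(B[[x]],d+\delta)$.
We set
$$
w(B):=\min\{w(B,\varepsilon)\mid \varepsilon\text{ is a deformation of }B\text{ over }k[[t]]\}.
$$
\end{defn}

By Lemma \ref{perturbation},
\begin{equation}\label{rank-formula}
w(B,\delta)=\dim H^\bullet(B)-2\rk\partial_\delta,
\end{equation}
where the rank is taken over the fraction field of $k[[x]]$.
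Formula \eqref{transfer} commutes with substitution of variables.
For a deformation $\varepsilon$ over $k[[t]]$, the number $w(B,\varepsilon)$ is therefore unchanged by the substitution $t\mapsto t^2$.
It also depends only on the isomorphism class of the complex $(B[[t]],d+\varepsilon)$ after inverting $t$.

\subsection{Versal deformations}
The linear coefficients of a deformation are cocycles.
We call the deformation {\it versal} if their classes span $\Ext^1(B,B)$.
An {\it arc} is an $r$-tuple $x(t)$ of elements of $tk[[t]]$.

\begin{lem}\label{nc-versal}
Suppose that $\Ext^2(B,B)=0$, and let $e_1,\dots,e_r$ be cocycles whose classes form a basis of $\Ext^1(B,B)$.
Then there is a series $\delta=\sum_\alpha\delta_\alpha x_\alpha$ in non-commuting variables $x_1,\dots,x_r$, with $\delta_\alpha\in\End^1_\Lambda(B)$ and linear part $\sum e_ix_i$, such that $(d+\delta)^2=0$.
Here $\alpha$ runs over the non-empty words in $1,\dots,r$.
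In particular, letting the variables commute gives a versal deformation of $B$.
\end{lem}

\begin{proof}
We must solve $[d,\delta_\alpha]=-\sum_{\alpha=\beta\gamma}\delta_\beta\delta_\gamma$.
Suppose that this is done for all words shorter than $\alpha$.
In the differential of the right-hand side, each term $\delta_{\beta_1}\delta_{\beta_2}\delta_{\beta_3}$ with $\alpha=\beta_1\beta_2\beta_3$ occurs twice, with opposite signs.
So the right-hand side is a cocycle of degree two, hence a coboundary.
\end{proof}

\begin{lem}\label{versal}
Let $\delta(x)$ be a versal deformation of $B$.
\begin{enumerate}
\item For every deformation $\varepsilon$ over $k[[t]]$, there are an arc $x(t)$ and an element $u\in1+t\End^0_\Lambda(B)[[t]]$ with $u\big(d+\delta(x(t))\big)u^{-1}=d+\varepsilon$.
\item For every arc $x(t)$, there is an arc $y(t)\equiv x(t) \bmod t^2$ with $w(B,\delta(y(t)))=w(B,\delta)$.
\item We have $w(B)=w(B,\delta)$.
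\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that the equality holds modulo $t^n$, where $n\geq1$.
Let $c$ be the coefficient of $t^n$ in the right-hand side minus the left-hand side.
Both sides square to zero, so $c$ is a cocycle.
Write $c=\sum c_ie_i+[d,g]$, where the $e_i$ are the linear coefficients of $\delta$ and $c_i\in k$.
Replace $x_i(t)$ by $x_i(t)+c_it^n$ and $u$ by $(1-t^ng)u$.
The equality then holds modulo $t^{n+1}$, and the process converges.

(2) Let $f\in k[[x]]$ be a non-zero minor of $\partial_\delta$ of maximal size, with $f=1$ if $\partial_\delta=0$.
The series $f(x(t)+z)\in k[[t,z]]$ is non-zero, since it equals $f(z)$ at $t=0$.
Hence $f(x(t)+t^2z)$ is non-zero too, and its coefficients as a series in $t$ are polynomials in $z$.
As $k$ is infinite, there is $c\in k^r$ with $f(x(t)+t^2c)\neq0$.
Take $y(t)=x(t)+t^2c$ and use \eqref{rank-formula}.

(3) Substitution cannot increase the rank of $\partial_\delta$, so (1) gives $w(B)\geq w(B,\delta)$. The reverse inequality follows from (2).
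\end{proof}

\begin{cor}\label{invariance}
If $\Ext^2(B,B)=0$, then $w(B)$ depends only on the isomorphism class of $B$ in $\Perf(\Lambda)$.
\end{cor}

\begin{proof}
If $f\colon B\to B'$ is a homotopy equivalence, then $B\oplus\Cone(f)\cong B'\oplus\Cone(\mathrm{id}_B)$ as DG modules.
So it suffices to compare $B$ with $B\oplus C$ for $C$ contractible.
A versal deformation of $B$, extended by zero, is a versal deformation of $B\oplus C$ with the same cohomology.
Now apply Lemma \ref{versal}(3).
\end{proof}

\subsection{Extensions and multiples}
We now prove the two properties of $w$ on which everything rests.

\begin{prop}\label{extension}
Let $B'\to B\to B''$ be a triangle in $\Perf(\Lambda)$, and set $B_0:=B'\oplus B''$.
If $\Ext^2(B_0,B_0)=0$, then $w(B)=w(B_0)$.
\end{prop}

\begin{proof}
We have $\Ext^2(B,B)=0$.
By Corollary \ref{invariance}, we may take $B=(B_0,d+e)$, where $d$ is the differential of $B_0$ and $e\colon B''\to B'$ is closed of degree one.
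Let $g$ act by $t$ on $B'$ and by $1$ on $B''$.
Then $g(d+e)g^{-1}=d+te$, and conjugation by $g^{\pm1}$ lowers the order in $t$ by at most one.

Let $\varepsilon(t)$ be a deformation of $B$. Then
$$
g\big(d+e+\varepsilon(t^2)\big)g^{-1}=d+te+g\,\varepsilon(t^2)\,g^{-1}
$$
is congruent to $d$ modulo $t$.
It defines a deformation of $B_0$ with the same value of $w$.
Hence $w(B_0)\leq w(B)$.

Conversely, let $\delta$ be a versal deformation of $B_0$.
Since $te$ is a deformation of $B_0$, Lemma \ref{versal}(1) gives $x(t)$ and $u$ with $u\big(d+\delta(x(t))\big)u^{-1}=d+te$.
Choose $y(t)$ as in Lemma \ref{versal}(2). Then
$$
u\big(d+\delta(y(t))\big)u^{-1}=d+te+t^2\eta
$$
for some $\eta\in\End^1_\Lambda(B_0)[[t]]$.
Conjugating by $g^{-1}$ gives $d+e+t^2g^{-1}\eta g$, which is congruent to $d+e$ modulo $t$.
This defines a deformation of $B$ whose value of $w$ is $w(B_0,\delta)=w(B_0)$.
Hence $w(B)\leq w(B_0)$.
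\end{proof}

\begin{prop}\label{divisibility}
If $\Ext^2(B,B)=0$, then $w(B^{\oplus N})$ is divisible by $N$ for every $N\geq1$.
\end{prop}

\begin{proof}
Let $\delta=\sum\delta_\alpha x_\alpha$ be as in Lemma \ref{nc-versal}.
Inserting it in \eqref{transfer} gives a series $\partial=\sum\partial_\alpha x_\alpha$ in non-commuting variables, whose coefficients are endomorphisms of $H^\bullet(B)$.
Let $Y=(Y_1,\dots,Y_r)$ be $N\times N$ matrices whose entries are independent commuting variables.
Then $\sum\delta_\alpha\otimes Y_\alpha$ is a versal deformation of $B^{\oplus N}=B\otimes k^N$.
Its transferred differential is $\partial(Y)=\sum\partial_\alpha\otimes Y_\alpha$.
By \eqref{rank-formula} and Lemma \ref{versal}(3),
$$
w(B^{\oplus N})=N\dim H^\bullet(B)-2q,\qquad q:=\rk\partial(Y).
$$
It suffices to show that $N$ divides $q$, and we may assume $q>0$.

Choose a central division algebra $\Delta$ of degree $N$ over some field $K\supset k$.
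One example is the twisted Laurent series ring $k(v_1,\dots,v_N)((z;\sigma))$, where $\sigma$ permutes the $v_i$ cyclically.
Fix an isomorphism $\Delta\otimes_K\overline{K}\cong M_N(\overline{K})$.
Since $K$ is infinite, $\Delta^r$ is Zariski dense in $M_N(\overline{K})^r$.

Take a non-zero $q\times q$ minor of $\partial(Y)$, and a point $a\in\Delta^r$ at which one of its homogeneous components does not vanish.
Then $\partial(ta)$ has rank exactly $q$ over $\overline{K}((t))$.
But $\partial(ta)$ is also a square matrix of size $\dim H^\bullet(B)$ over the division ring $\Delta((t))$.
Row and column operations over this ring reduce it to a diagonal matrix with entries $0$ and $1$.
Under the embedding $\Delta((t))\subset M_N(\overline{K}((t)))$, each entry $1$ contributes $N$ to the rank.
Hence $N$ divides $q$.
\end{proof}

\section{Generators of phantoms}\label{generators}

This section is devoted to the proof of Theorem \ref{main-generator}.
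Let $\CA$ and $G$ be as in that theorem.
Using Proposition \ref{dg-model}, we identify $\CA$ with $\Perf(\Lambda)$ and $G$ with $\Lambda$.
The proof consists of two propositions.

\begin{prop}\label{to-zero}
If the class of $G$ in $K_0(\CA)$ is torsion, then $w(G^{\oplus N})=0$ for all large $N$.
\end{prop}

\begin{proof}
{\bf Step 1: There is a list $J$ with $0\in G[J]$ and $\mathrm{ind}(J)\neq0$.}
Suppose not.
If $B$ lies in both $G[J]$ and $G[J']$, then the triangle $B\to0\to B[1]$ exhibits the zero object by a list of index $\mathrm{ind}(J)-\mathrm{ind}(J')$.
So $\mathrm{ind}(J)$ depends only on $B$.
It is additive on triangles, and therefore defines a homomorphism $K_0([G])\to\ZN$ sending the class of $G$ to $1$.
Every object of $\CA$ is a direct summand of an object of $[G]$, so $K_0([G])\to K_0(\CA)$ is injective by Thomason's theorem \cite[Corollary 2.3]{Tho97}.
Thus the class of $G$ has infinite order in $K_0(\CA)$, a contradiction.

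{\bf Step 2: The sequence $w(G^{\oplus N})$ is bounded.}
By Lemma \ref{sorting} and a shift, we may assume that $J$ is non-decreasing with entries in $\{0,\dots,l\}$.
Let $n_j$ be the number of entries equal to $j$.
There is a chain of morphisms
$$
0=T_{-1}\longrightarrow T_0\longrightarrow\cdots\longrightarrow T_l=0
$$
with $\Cone(T_{j-1}\to T_j)\cong F_j[j]$, where $F_j$ is an iterated extension of $n_j$ copies of $G$.
Setting $Z_j:=T_j[-j]$, we get triangles
\begin{equation}\label{syzygies}
Z_j\longrightarrow F_j\longrightarrow Z_{j-1}\quad(0\leq j\leq l),\qquad Z_{-1}=Z_l=0.
\end{equation}

Consider the class $\mathcal{F}:=[G]_{\leq0}\cap[G]_{\geq0}$.
It contains $G$ and is closed under extensions.
We have $\Ext^2(P,Q)=0$ for $P\in[G]_{\leq0}$ and $Q\in[G]_{\geq0}$, and so for all $P,Q\in\mathcal{F}$.
The part of the chain before $T_j$ shows that $T_j\in[G]_{\leq j}$.
The part after it shows that $T_j[1]=\Cone(T_j\to T_l)$ lies in $[G]_{\geq j+1}$.
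Hence $Z_j\in\mathcal{F}$.

Proposition \ref{extension} applies to every triangle in $\mathcal{F}$, and we may add any $C\in\mathcal{F}$ to the first two terms of such a triangle.
Applying it to the extensions defining $F_j$ and to \eqref{syzygies}, we obtain
$$
w(C\oplus G^{\oplus n_j})=w(C\oplus F_j)=w(C\oplus Z_j\oplus Z_{j-1})\qquad\text{for all }C\in\mathcal{F}.
$$
Let $a$ be the sum of the $n_j$ with $j$ even, and $b$ the sum of those with $j$ odd.
We use the last equality successively for all even $j$, and separately for all odd $j$.
This gives
$$
w(G^{\oplus(n+a)})=w(G^{\oplus n}\oplus Z_0\oplus\cdots\oplus Z_{l-1})=w(G^{\oplus(n+b)})
$$
for all $n\geq0$.
Since $a-b=\mathrm{ind}(J)\neq0$, the sequence $w(G^{\oplus N})$ is eventually periodic, and hence bounded.

By Proposition \ref{divisibility}, its $N$-th term is a non-negative multiple of $N$. So it vanishes for large $N$.
\end{proof}

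\begin{prop}\label{silting}
If $w(G^{\oplus N})=0$ for some $N\geq1$, then $\CA$ has a classical generator $Z$ with $\Ext^i(Z,Z)=0$ for all $i\geq1$.
\end{prop}

\begin{proof}
Let $\varepsilon$ be a deformation of $B:=G^{\oplus N}$ over $k[[t]]$ with $w(B,\varepsilon)=0$.
Regard $Z:=(B[[t]],d+\varepsilon)$ as a DG $\Lambda$-module.
By Lemma \ref{perturbation}, its total cohomology is a finitely generated torsion $k[[t]]$-module, so it is finite-dimensional over $k$.
Hence $Z\in\Perf(\Lambda)$ by Proposition \ref{dg-model}.

Multiplication by $t$ is an endomorphism of $Z$, and $\Cone(t^m)\cong Z/t^mZ$ is an iterated extension of $m$ copies of $B$.
The case $m=1$ shows that $Z$ is a classical generator.

The category $\Perf(\Lambda)$ is idempotent complete with finite-dimensional morphism spaces.
So Fitting's lemma gives $Z\cong Z'\oplus Z''$, with $t$ nilpotent on $Z'$ and invertible on $Z''$.
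As $t$ is nilpotent on $H^\bullet(Z)$, we have $Z''=0$.
Thus $t^m=0$ in $\Perf(\Lambda)$ for some $m$, and
$$
Z\oplus Z[1]\cong Z/t^mZ.
$$
The right-hand side is an iterated extension of copies of $G$, so it has no self-extensions of degree $\geq2$.
Therefore $\Ext^i(Z,Z)=\Ext^{i+1}(Z[1],Z)=0$ for $i\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-generator}]
If the class of $G$ has infinite order, there is nothing to prove.
Otherwise, let $Z\neq0$ be given by Propositions \ref{to-zero} and \ref{silting}.
Applying Proposition \ref{dg-model} to $Z$ gives $\CA\simeq\Perf(\Lambda')$, where $H^i(\Lambda')=0$ for $i>0$.
We may replace $\Lambda'$ by its quasi-isomorphic subalgebra $\tau_{\leq0}\Lambda'$.
Then $H^0(\Lambda')$ is a finite-dimensional DG $\Lambda'$-module, so it defines an object $S\in\CA$.
The Euler form satisfies $\chi(Z,S)=\dim H^0(\Lambda')>0$.
Hence the class of $Z$ has infinite order.
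\end{proof}

\section{Fullness on surfaces}\label{surfaces}

In this section, $X$ is a smooth projective surface over $k$.

\subsection{A generator of the orthogonal complement}
Let $U$ be a coherent sheaf with $\Ext^2(U,U)=0$, and suppose that the thick subcategory $\CB$ generated by $U$ is admissible.
We put no condition on $\Ext^1(U,U)$.
Set $\CA=\CB^\perp$, and use the notation of \eqref{decomposition}.
Recall that $\Ext^i$ between coherent sheaves on $X$ vanishes for $i\geq3$.

\begin{lem}\label{projection}
Let $V\in\DC(X)$ satisfy $\Ext^i(U,V)=0$ for $i\geq2$.
Then $B_V$ is a direct summand of an object of $[U]_{\geq-1}$.
\end{lem}

\begin{proof}
The object $B_V$ is a direct summand of some $B\in[U]$.
By Lemma \ref{sorting}, there is a triangle $B_-\to B\to B_+$ with $B_-\in[U]_{\leq-2}$ and $B_+\in[U]_{\geq-1}$.
By semi-orthogonality and the hypothesis,
$$
\Hom(B_-,B_V)=\Hom(B_-,V)=0.
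$$
So the projection $B\to B_V$ factors through $B_+$, and $B_V$ is a direct summand of $B_+$.
\end{proof}

\begin{thm}\label{sheaf-generated}
In the situation above, either $\CA=0$ or $K_0(\CA)\otimes\QN\neq0$.
\end{thm}

\begin{proof}
If $U$ has rank zero, then $A_{\CO_X}$ has rank one, so its class has infinite order.
Suppose that $U$ has positive rank.
Fix a very ample line bundle $\CO_X(1)$.
For $j\gg0$, we have $H^1(X,U(j))=0$, and $U(j)$ has a section that is non-zero at the generic point.
Hence, for $m\gg0$, the sheaf $F:=\bigoplus_{i=0}^2\CO_X(-m+i)$ satisfies $\Ext^1(F,U)=0$ and fits in an exact sequence
$$
0\longrightarrow F\longrightarrow U^{\oplus3}\longrightarrow V\longrightarrow0.
$$
By Proposition \ref{orlov}, the object $A_V\cong A_F[1]$ is a classical generator of $\CA$.

The exact sequence $\Ext^1(F,U)\to\Ext^2(V,U)\to\Ext^2(U^{\oplus3},U)$ gives $\Ext^2(V,U)=0$.
For every sheaf $M$, the group $\Ext^2(M,V)$ is a quotient of $\Ext^2(M,U^{\oplus3})$, because $\Ext^3(M,F)=0$.
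Hence $\Ext^2(U,V)=\Ext^2(V,V)=0$.

By Lemma \ref{projection} and the vanishing of $\Ext^i(V,U)$ for $i\geq2$, we have $\Ext^{i+1}(V,B_V)=0$ for $i\geq2$.
The exact sequence
$$
\Ext^i(V,V)\longrightarrow\Ext^i(V,A_V)\longrightarrow\Ext^{i+1}(V,B_V)
$$
now gives $\Ext^i(A_V,A_V)=\Ext^i(V,A_V)=0$ for $i\geq2$.
We conclude by Theorem \ref{main-generator}.
\end{proof}

\subsection{Proof of Theorem \ref{main-full}}
The sheaf $U=\bigoplus E_i$ satisfies $\Ext^2(U,U)=0$ and generates an admissible subcategory with Grothendieck group $\ZN^n$.
If $\dim K_0(X)\otimes\QN=n$, as is the case for rational surfaces, then the collection is full by Theorem \ref{sheaf-generated}.
In general, we reach this situation by reduction modulo a prime.

The classes of the $E_i$ span the numerical Grothendieck group over $\QN$, so some $E_i$ has positive rank.
The trace map $\Ext^2(E_i,E_i)\to H^2(X,\CO_X)$ is then surjective.
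Hence $p_g(X)=0$ and $n=\rho(X)+2=b_2(X)+2$.

Spread out $X$ to a smooth projective family $\CX$ over a regular finitely generated subring $R\subset\CN$, with a relatively very ample $\CO_{\CX}(1)$.
Spread out the $E_i$ to $R$-flat sheaves $\mathcal{E}_i$.
After localizing $R$, all modules $\Ext^j(\mathcal{E}_i,\mathcal{E}_{i'})$ are free.
On every geometric fiber we then have an exceptional collection of $n$ sheaves with no $\Ext^2$.
Write $\mathrm{L}_i(M)=\Cone(\RHom(\mathcal{E}_i,M)\otimes_R\mathcal{E}_i\to M)$, and set
$$
\mathcal{G}:=\mathrm{L}_1\cdots\mathrm{L}_n\big(\CO_{\CX}\oplus\CO_{\CX}(1)\oplus\CO_{\CX}(2)\big).
$$
This perfect complex restricts on every geometric fiber to a classical generator of the right orthogonal complement of the collection.

Let $X_s$ be a geometric fiber over a closed point, so that $X_s$ is a surface over $\overline{\mathbb{F}}_p$.
All points of abelian varieties over $\overline{\mathbb{F}}_p$ are torsion.
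So $\Pic^0(X_s)$ is torsion, and so is the Chow group of zero-cycles of degree zero, since it is generated by images of Jacobians.
Therefore
$$
\dim K_0(X_s)\otimes\QN=\rho(X_s)+2\leq b_2(X)+2=n.
$$
Theorem \ref{sheaf-generated} now gives $\mathcal{G}|_{X_s}=0$.
The image of the support of $\mathcal{G}$ in $\operatorname{Spec}R$ is thus a proper closed subset.
Hence $\mathcal{G}|_X=0$, and the collection is full on $X$. \qed

\section{Applications}\label{applications}

\subsection{Anticanonical surfaces}
In this subsection, $k=\CN$.

\begin{proof}[Proof of Theorem \ref{main-anticanonical}(1)]
A non-zero section of $\omega_X^{-1}$ gives an injection $E_i\otimes\omega_X\to E_i$.
For $i<j$, Serre duality yields
$$
\Ext^2(E_i,E_j)^\vee=\Hom(E_j,E_i\otimes\omega_X)\subset\Hom(E_j,E_i)=0.
$$
So Theorem \ref{main-full} applies.
\end{proof}

For part (2) we use the following three results.
\begin{enumerate}
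\item[(a)] If a smooth complex projective surface $Y$ has a smooth anticanonical curve $C$ and $\Pic(Y)\to\Pic(C)$ is injective, then $\DC(Y)$ has no phantoms \cite[Theorem 1.1]{BK25}.
\item[(b)] Let $\CX\to S$ be a smooth projective family over a smooth curve, and let $0\in S$.
After passing to an \'etale neighborhood of $0$, every semi-orthogonal decomposition of $\DC(X_0)$ extends to an $S$-linear one of $\DC(\CX)$ \cite{BOR20}.
This induces a decomposition on each fiber. The projection functors have kernels on $\CX\times_S\CX$ that restrict to the kernels for the fibers \cite{Kuz11}.
\item[(c)] If $P$ is the kernel of the projection onto $\CA$, then $\HH^\bullet(\CA)=\Ext^\bullet(P,P)$, and this depends only on the DG category $\CA$ \cite{Kuz09}.
\end{enumerate}

The next lemma is a form of the irreducibility of the moduli of anticanonical pairs, for which see Rains \cite{Rai13}.

\begin{lem}\label{smoothing}
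Let $X$ be a rational surface with $|-K_X|\neq\emptyset$.
Then some iterated blow-up of $X$ is a fiber of a smooth projective family over a smooth connected curve in which all but countably many fibers satisfy the hypothesis of {\rm(a)}.
\end{lem}

\begin{proof}
Let $D\in|-K_X|$. Blowing up a point of $D$ gives another surface with an effective anticanonical divisor.
Suppose that there is a birational morphism $f\colon X\to\mathbf{F}_e$ with $e\neq1$.
If $e\geq2$, the anticanonical divisor $f_*D$ is not supported on the negative section.
So we can choose a point of $f_*D$, off the negative section if there is one, over which $f$ is an isomorphism.
The blow-up of $X$ at this point maps to $\mathbf{F}_{|e-1|}$.
Repeating this, we may assume that $X$ is obtained from $\PB^2$ by $m$ blow-ups.
Each center then lies on the image of $D$.

Let $M_0=|\CO_{\PB^2}(3)|$, and let $\mathcal{D}_0\subset\CX_0=\PB^2\times M_0$ be the universal cubic.
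Inductively, set $M_{i+1}=\mathcal{D}_i$, and let $\CX_{i+1}$ be the blow-up of $\CX_i\times_{M_i}M_{i+1}$ along the diagonal section.
Let $\mathcal{D}_{i+1}$ be the pullback of $\mathcal{D}_i$ minus the exceptional divisor.
Each $\mathcal{D}_i$ is an effective Cartier divisor containing no fiber of $\CX_i\to M_i$, so it is flat over $M_i$.
Its general fiber is a smooth cubic. By induction, every $M_i$ is irreducible.

The surface $X$ is a fiber of $\CX_m\to M_m$.
Outside a countable union of proper closed subsets of $M_m$, the fiber is the blow-up at points of a smooth cubic whose classes, together with the hyperplane class, are independent in the Picard group of the cubic.
Such a fiber satisfies the hypothesis of (a).
Pull the family back to the normalization of an irreducible curve joining the point of $X$ to one such point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-anticanonical}(2)]
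Let $\CA\subset\DC(X)$ be a phantom with $\HH^{-1}(\CA)=0$.
Pulling $\CA$ back along blow-ups, we may assume that $X=X_0$ for a family $\CX\to S$ as in Lemma \ref{smoothing}.
By (b), we may assume that $\CA$ extends to admissible subcategories $\CA_s\subset\DC(X_s)$, with a projection kernel $P$ on $\CX\times_S\CX$.
We may also assume that $S$ is connected and affine, and that a function $t$ cuts out the reduced point $0$.

The action of $P_s$ on cohomology is locally constant in $s$.
For a rational surface $Y$, the group $K_0(Y)$ is a lattice in $H^\bullet(Y,\QN)$.
So this action vanishes at $s=0$, and therefore $K_0(\CA_s)=0$ and $\HH_\bullet(\CA_s)=0$ for all $s$.
By (a), we have $P_s=0$ for some $s$.
Thus $P$ is supported on finitely many fibers.
After shrinking $S$, we get $t^m\,\mathrm{id}_P=0$ for some $m$.

By (c), there is an exact sequence
$$
\HH^{-1}(\CA)\longrightarrow\Hom(P,P)\xrightarrow{\ t\ }\Hom(P,P).
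$$
So $t$ acts injectively, and $\mathrm{id}_P=0$.
Hence $\CA=0$, a contradiction.
\end{proof}

\begin{cor}\label{threshold}
Let $X$ be a smooth complex projective surface of one of the following kinds:
\begin{enumerate}
\item a rational surface with $\rho(X)\leq10$;
\item a toric surface;
\item the blow-up of $\mathbf{F}_e$ at fewer than $6+\max\{3,e\}$ points, possibly infinitely near.
\end{enumerate}
Then every exceptional collection of vector bundles of maximal length on $X$ is full, and $X$ has no phantom with $\HH^{-1}=0$.
\end{cor}

\begin{proof}
In each case $X$ is rational and $|-K_X|\neq\emptyset$.
In (1), Riemann--Roch gives $h^0(-K_X)\geq K_X^2+1=11-\rho(X)$.
In (2), take the toric boundary.
In (3), we have $h^0(-K_{\mathbf{F}_e})=6+\max\{3,e\}$, and each blow-up lowers $h^0(-K)$ by at most one.
\end{proof}

Krah's surface has Picard number $11$, so the bound in (1) is sharp.
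The number $6+\max\{3,e\}$ is the one at which \cite[Conjecture 4.11]{KKL+26} predicts a phantom orthogonal to line bundles. Part (3) shows that it cannot be lowered for any position of the points.

\subsection{Bounded $t$-structures}

\begin{proof}[Proof of Theorem \ref{main-t}]
Set $U=\bigoplus E_i$ and $\CA=\langle E_1,\dots,E_m\rangle^\perp$.
The sheaves $M$ with $\Ext^2(U,M)=0$ are closed under quotients and extensions.
Since $\mathrm{Coh}(X)$ is noetherian, they form a torsion class.
Tilting gives a bounded $t$-structure on $\DC(X)$ with connective part
$$
\mathcal{U}=\{V\mid\mathcal{H}^i(V)=0\text{ for }i>0,\ \ \Ext^2(U,\mathcal{H}^0(V))=0\}.
$$
We have $U\in\mathcal{U}$, and $\Ext^i(U,V)=0$ for $V\in\mathcal{U}$ and $i\geq2$.
By Lemma \ref{projection}, if $V\in\mathcal{U}$ then $B_V[1]\in\mathcal{U}$, and hence $A_V\in\mathcal{U}$.

Let $A\in\CA$, and let $c\colon V\to A$ be its truncation in $\mathcal{U}$.
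The map $c$ factors through $V\to A_V$, because $A\in\CA$.
The resulting map $A_V\to A$ factors through $c$, because $A_V\in\mathcal{U}$.
By the universal property of $c$, the composite $V\to A_V\to V$ is the identity.
So $V$ is a direct summand of $A_V$ and lies in $\CA$.
Thus the $t$-structure restricts to $\CA$.
\end{proof}

In particular, \cite[Question 1.1]{KLP26} has a positive answer for the orthogonal complement of any exceptional collection of vector bundles on a surface with $|-K_X|\neq\emptyset$.

\section{Final remarks}\label{final}

\subsection{A numerical test}
Let $H$ be an ample divisor on a complex surface $X$, and let $\{E_1,\dots,E_n\}$ be an exceptional collection of maximal length consisting of $\mu_H$-semistable bundles.
If it is not full, then Theorem \ref{main-full} and Serre duality give a non-zero map $E_j\to E_i\otimes\omega_X$ for some $i<j$. Hence
$$
\mu_H(E_i)-\mu_H(E_j)\geq-K_X\cdot H.
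$$
So the collection is full whenever this inequality fails for all $i<j$. This happens, for example, when $K_X\cdot H<0$ and the slopes do not decrease.

\subsection{What remains of Conjecture B}
Our results do not exclude every phantom on an anticanonical rational surface.
A counterexample would have $\HH^{-1}\neq0$ and would disappear in the family of Lemma \ref{smoothing}.
By Theorem \ref{sheaf-generated}, its orthogonal complement could not be generated by a sheaf $U$ with $\Ext^2(U,U)=0$.
We do not know whether an exceptional collection of complexes can produce such a category.

\end{document}
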